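\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ab}{\mathfrak a}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Riesz transforms on solvable Lie groups]{Riesz transforms associated with sub-Laplacians on solvable Lie groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G=N\rtimes\R^r$, where $N$ is a simply connected nilpotent Lie group and some element of $\R^r$ acts on its Lie algebra by a derivation without purely imaginary eigenvalues. Let
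\[
L=-\sum_j X_j^2
\]
be any left-invariant sub-Laplacian on $G$. We prove that the Riesz transforms $X_jL^{-1/2}$ are bounded on $L^p(G)$ for all $1<p<\infty$. This settles the $L^p$ problem for Iwasawa groups $NA$ of every rank, for all Heintze groups and for the group $\mathrm{Sol}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a nontrivial connected, simply connected nilpotent Lie group, let $A=\R^r$, and let $G=N\rtimes A$, with Lie algebra $\g=\n\oplus\ab$. Our only assumption is that
\begin{equation}\label{H}
\text{for some } H_0\in\ab,\ \ \ad H_0|_{\n}\ \text{has no eigenvalue in } i\R .
\end{equation}
Given finitely many left-invariant vector fields $X_j$ which generate $\g$ as a Lie algebra, we put
\[
L=-\sum_jX_j^2,\qquad P_t=e^{-tL},\qquad \nabla f=(X_jf)_j .
\]
Lebesgue spaces are taken with respect to the right Haar measure. The operator $L$ is nonnegative, self-adjoint and injective on $L^2(G)$, and $\|\nabla f\|_2=\|L^{1/2}f\|_2$. So the Riesz transforms $X_jL^{-1/2}$ are contractions on $L^2(G)$. Our purpose is to bound them on $L^p(G)$.

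Condition \eqref{H} holds for:
\begin{enumerate}[\rm (a)]
\item the Iwasawa group $NA$ of any symmetric space of noncompact type, with $H_0$ in the positive Weyl chamber;
\item Heintze groups, where $r=1$ and all eigenvalues have positive real part;
\item the groups $\R^d\rtimes\R^r$ with a diagonal action by nonzero weights, such as the unimodular group $\mathrm{Sol}=\R^2\rtimes\R$ with weights $\pm1$.
\end{enumerate}

\bigskip

\noindent\textbf{Riesz transforms on Lie groups.} It is an old problem whether the Riesz transforms of a sub-Laplacian on a connected Lie group are bounded on $L^p$ for all $1<p<\infty$. The answer is positive for groups of polynomial growth \cite{Al}. It is also positive for non-amenable groups, where $L$ has a spectral gap \cite{Lo}. What remains are the amenable groups of exponential growth, which have neither the doubling property nor a spectral gap. All groups satisfying \eqref{H} are of this kind.

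The first results for such groups concerned the affine group \cite{GS,Sj}. The Calder\'on--Zygmund theory of Hebisch and Steger \cite{HS} gives the range $1<p\le2$ when suitable $L^1$ gradient bounds for the heat kernel are available; see also \cite{He,MV}. It does not give $p>2$. That range was obtained by Martini \cite{Ma} for $ax+b$ groups, by Martini and Plewa \cite{MP} for Carnot groups extended by their dilations, and in 2026 by Liu and Martini \cite{LM} for Damek--Ricci spaces. For endpoint results on the latter, see \cite{BL}. In all these papers $r=1$, the group $A$ acts by dilations, and $L$ is a distinguished operator. To our knowledge, apart from direct products of these examples, the range $p>2$ was open in higher rank, for $\mathrm{Sol}$, and for general sub-Laplacians in rank one.

\begin{thm}\label{main}
Assume \eqref{H}. For every left-invariant sub-Laplacian $L=-\sum_jX_j^2$ on $G$, the Riesz transforms $X_jL^{-1/2}$ are bounded on $L^p(G)$ for all $1<p<\infty$.
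\end{thm}

\begin{cor}\label{cor}
Assume \eqref{H} and let $1<p<\infty$. Then $\|\nabla f\|_p\sim\|L^{1/2}f\|_p$ for $f\in C_c^\infty(G)$, and the operators $X_iL^{-1}X_j$ are bounded on $L^p(G)$.
\end{cor}

\bigskip

\noindent\textbf{A critical function associated with $L$.} Our starting point is an idea from Bui's work \cite{B} on the Bessel operator on $(0,\infty)^n$. There a critical function $\rho$, comparable to the distance to the boundary, separates two regimes. At scales below $\rho$ the heat kernel is as regular as a Euclidean one. At scales above $\rho$ it is small, by a power of $\rho/\sqrt t$. This decay makes the integrals in $t$ converge, and it replaces smoothness in the proof that the Riesz kernels are H\"older continuous.

A group has no boundary. On the $ax+b$ group, however, a partial Fourier transform turns $L$ into $-\partial_u^2+\xi^2e^{2u}$. At large scales this resembles the Bessel operator with $\nu=1/2$ on the half-line $u<-\log|\xi|$, and the distance to the endpoint is $-\frac12\log(\xi^2e^{2u})$. We therefore take as critical function the \emph{operator}
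\[
\rho=-\tfrac12\log\N,
\]
where $\N$ is a Laplacian along the cosets of $N$. Separating the two regimes gives the following H\"older estimate. Here $R_hf(x)=f(xh)$, and $d(h)$ is the Carnot--Carath\'eodory distance from $h$ to the identity.

\begin{thm}\label{holder}
Assume \eqref{H}. There is $b>0$ such that, for fixed $X\in\g$ and $Y\in\n$, and for all $t\ge2$ and $h\in G$,
\[
\|YP_t\|_{2\to2}\lesssim t^{-1/2-b},\qquad
\|(R_h-1)XP_t\|_{2\to2}\lesssim \frac1{\sqrt t}\Big(\frac{1+d(h)}{\sqrt t}\Big)^{b}.
\]
\end{thm}

\bigskip

Unlike \cite{B}, we have no formula for the heat kernel. We derive the decay near the boundary from a Hardy inequality, by the absorption argument of Wannebo \cite{W}. We then compare the energies of a function and of its translates, as Savar\'e \cite{Sa} did in Lipschitz domains. The spectral theory of $\N$ is also used, in a different way, in \cite{MP}. That diffusion on solvable groups resembles Brownian motion in a convex polyhedron is a theme of Varopoulos \cite{V}.

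To leave $L^2$, we prove an almost Lipschitz estimate for the heat measures, with errors controlled by ergodic maximal functions (Proposition \ref{key}). It rests on the Wiener--Hopf factorization of random walks \cite[Chapter XII]{F}. The gain in $L^2$ is then interpolated with this estimate, in the manner of \cite{DR}.

Our method does not cover amenable groups outside the class \eqref{H}, and it gives no endpoint estimates.

\bigskip

The letters $C,c$ stand for positive constants whose values may vary. They may depend on $G$, on $L$, and on fixed vector fields and exponents. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for a two-sided bound. Functions are real-valued unless a functional calculus requires otherwise. For a finite signed measure $\nu$ on $G$, $|\nu|$ is its variation and $\|\nu\|=|\nu|(G)$. Its images under $x\mapsto gx$ and $x\mapsto x^{-1}$ are denoted by $g\nu$ and $\check\nu$.

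\section{Some estimates for the heat semigroup}

\subsection{Preliminaries}
In the coordinates $x=na$, the right Haar measure is $dn\,da$. Each $R_g$ is an isometry of $L^p(G)$, and $X\in\g$ acts as the skew-adjoint generator of $R_{\exp sX}$. Put $R_\nu=\int R_g\,d\nu(g)$. Then
\[
R_{\nu*\nu'}=R_\nu R_{\nu'},\qquad R_\nu^*=R_{\check\nu},\qquad \|R_\nu\|_{p\to p}\le\|\nu\|.
\]
Fix an inner product on $\g$. We have $d(\exp X)\lesssim1+|X|$ and, for some $c_1>0$,
\begin{equation}\label{Ad}
XR_g=R_g\Ad(g^{-1})X,\qquad \|\Ad(g)\|\le e^{c_1d(g)},\qquad \Ad(g)X-X\in\n .
\end{equation}
If $\gamma$ is a shortest horizontal curve from the identity to $g$, then
\begin{equation}\label{path}
R_gv-v=\int_0^{d(g)}\sum_j\kappa_j(\tau)R_{\gamma(\tau)}X_jv\,d\tau,\qquad \sum_j\kappa_j^2\le1 .
\end{equation}

We use three known facts, valid on every connected Lie group.

\begin{enumerate}[\rm (F1)]
\item $P_t=R_{\mu_t}$, where $\mu_t=\check\mu_t$ is a probability measure, and $P_t$ maps $L^2$ into the smooth vectors of $R$. For $X\in\g$ we have $XP_1=R_{\nu_X}$, where $\nu_X(G)=0$. The function $e^{cd(\cdot)}$ is integrable against $\mu_1$ and $|\nu_X|$ for every $c$. This follows from the small time Gaussian bounds \cite[Chapter V]{VSC}. In particular $\|(\exp X)\mu_1-\mu_1\|\le C|X|$, with $C$ independent of $X$.
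\item For $1<p<\infty$ there is $\varphi<\pi/2$ such that $\|\psi(L)\|_{p\to p}\lesssim\sup|\psi|$ for all bounded holomorphic $\psi$ on the sector $|\arg\lambda|<\varphi$ \cite{Co}. By Khintchine's inequality, with the supremum over the same sector,
\[
\Big\|\Big(\sum_k|\psi_k(L)f|^2\Big)^{1/2}\Big\|_p\lesssim\Big(\sup_\lambda\sum_k|\psi_k(\lambda)|\Big)\|f\|_p .
\]
\item For $1<p<\infty$ and $c_0$ large enough, $X_j(c_0+L)^{-1/2}$ is bounded on $L^p(G)$ \cite{BER,PV}.
\end{enumerate}

Since $\g/\n$ is abelian, the $X_j$ span $\g$ modulo $\n$. Hence the image of $\mu_k$ in $A$ is a nondegenerate centred Gaussian $\gamma_k$, with covariance proportional to $k$. Throughout, $Z_k=\xi_1\cdots\xi_k$ is the random walk with independent steps of law $\mu_1$.

Part (i) of the next lemma is the well-known exponential distortion of $N$; see \cite{O}.

\begin{lem}\label{geom}
\begin{enumerate}[\rm (i)]
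\item $1+d(na)\sim1+|a|+\log(1+|\log n|)$ for $n\in N$ and $a\in A$.
\item $\mu_k\{d>\Lambda\sqrt k\}\lesssim e^{-c\Lambda}$ for all integers $k\ge1$ and all $\Lambda\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{H}, $\n=\n^+\oplus\n^-$, where $\Ad(\exp\tau H_0)$ expands $\n^+$ and contracts $\n^-$ exponentially. Let $Y\in\n^\pm$. Conjugation by $\exp(\mp C\log(2+|Y|)H_0)$ moves $\exp Y$ into a fixed compact set, so $d(\exp Y)\lesssim\log(2+|Y|)$. Each term of the lower central series of $\n$ splits in the same way, so $\n$ has a Malcev basis contained in $\n^+\cup\n^-$. The associated coordinates of the second kind are polynomials in $\log n$. This gives the upper bound in (i).

Let $d_N$ be the distance to the identity in the left-invariant Riemannian metric of $N$. By nilpotency, $d_N(n)\le|\log n|\lesssim(1+d_N(n))^C$. Suppose that $na=g_1\cdots g_k$ with $g_j=n_ja_j$, and put $b_j=a_1\cdots a_j$. Then $n=\prod_jb_{j-1}n_jb_{j-1}^{-1}$, and so
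\begin{equation}\label{prod}
d_N(n)\le k\,e^{C\max_j|b_j|}\max_jd_N(n_j).
\end{equation}
Choosing $k\le d(na)+1$ and $d(g_j)\le1$ gives the lower bound in (i).

Now take $g_j=\xi_j$. By (i) and \eqref{prod},
\[
d(Z_k)\lesssim1+\log k+\max_{j\le k}|b_j|+\max_{j\le k}d(\xi_j).
\]
Here $(b_j)$ is a centred Gaussian random walk, and $d(\xi_j)$ has exponential moments. This proves (ii).
\end{proof}

\subsection{The critical function}
Let $(Y_i)$ be an orthonormal basis of $\n$, let $\nabla_Nv=(Y_iv)_i$, and let $\N$ be the operator associated with the form $\|\nabla_Nv\|_2^2$. Then $e^{-\tau\N}=R_{\eta_\tau}$, where $\eta_\tau$ is the heat measure of $N$. For $s\in\R$ define
\[
E_s=(1+e^{2s}\N)^{-1},\qquad F_s=1-E_s,\qquad D_s=e^s\N^{1/2}E_s .
\]
Thus $F_s=(1+e^{2(\rho-s)})^{-1}$ is a smooth version of the projection onto $\{\rho\le s\}$, and $\partial_sF_s=2D_s^2$. We measure the size of $v$ within distance $s$ of the boundary by
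\begin{equation}\label{K}
\|v\|_{(s)}^2:=\ip{F_sv,v}=\min_w\big(\|v-w\|_2^2+e^{2s}\|\nabla_Nw\|_2^2\big).
\end{equation}
The minimum is attained at $w=E_sv$. These seminorms increase with $s$, and $\|F_sv\|_2\le\|v\|_{(s)}\le\|v\|_2$. We write $\|\nabla v\|_{(s)}^2=\sum_j\|X_jv\|_{(s)}^2$.

\begin{lem}\label{crit}
\begin{enumerate}[\rm (i)]
\item For $X\in\g$, the operator $E_s$ preserves the domain of $X$, and
\[
|\ip{[X,E_s]v,w}|\lesssim\|D_sv\|_2\|D_sw\|_2 .
\]
\item There is $c_2\ge1$ such that, for all $s\ge1$ and all smooth vectors $v$,
\[
\|v\|_{(s)}\lesssim s\|\nabla v\|_{(c_2s)}+e^{-s}\|v\|_2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $g=\exp\tau X$. Since $\n$ is an ideal, $R_g\N R_g^{-1}$ is associated with the form $\ip{B(\tau)\nabla_Nv,\nabla_Nw}$, where $B$ is a smooth matrix function with $B(0)=I$. By the resolvent identity, $R_gE_sR_g^{-1}$ is differentiable in norm at $\tau=0$, with derivative
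\[
-e^{2s}(\nabla_NE_s)^*B'(0)\nabla_NE_s .
\]
So $E_s$ preserves the domain of $X$, and this derivative is $[X,E_s]$. Finally, $e^s\|\nabla_NE_sv\|_2=\|D_sv\|_2$.

(ii) By \eqref{Ad}, $\|\nabla_NR_gw\|_2\le e^{c_1d(g)}\|\nabla_Nw\|_2$. Hence \eqref{K} gives $\|R_gv\|_{(s)}\le\|v\|_{(s+c_1d(g))}$, and then \eqref{path} gives
\begin{equation}\label{tr}
\|R_gv-v\|_{(s)}\le d(g)\,\|\nabla v\|_{(s+c_1d(g))}.
\end{equation}
Take $\tau=e^{4s}$. Then
\[
\|e^{-\tau\N}v\|_{(s)}\le e^s\|\N^{1/2}e^{-\tau\N}v\|_2\le e^{-s}\|v\|_2 .
\]
By subadditivity, $\int d_N\,d\eta_\tau\lesssim\tau$. So outside a set of $\eta_\tau$-measure $O(e^{-s})$ we have $d_N(n)\le e^{5s}$, and therefore $d(n)\lesssim s$ by Lemma \ref{geom}. Apply \eqref{tr} to these $n$ in the identity $e^{-\tau\N}v-v=\int(R_nv-v)\,d\eta_\tau(n)$, and use the trivial bound for the others.
\end{proof}

The next proposition is our substitute for the boundary decay of the Bessel heat kernel.

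\begin{prop}\label{decay}
There is $\beta\in(0,1/2]$ such that, if $\|f\|_2=1$, $t\ge1$ and $s\ge1+\log t$, then
\[
\|\nabla P_tf\|_{(s)}^2\lesssim\frac1t\Big(\frac s{\sqrt t}\Big)^{\beta},\qquad
\|P_tf\|_{(s)}^2\lesssim\Big(\frac s{\sqrt t}\Big)^{2+\beta}.
\]
\end{prop}

\begin{proof}
Put $u=P_tf$, $s_*=1+\log t$, $\Phi(s)=\|\nabla u\|_{(s)}^2$ and $\Psi(s)=\|u\|_{(s)}^2$. Both functions are smooth and nondecreasing, with $\Phi\le1/t$ and $\Psi\le1$. By Lemma \ref{crit}(ii),
\begin{equation}\label{hardy}
\Psi(s)\lesssim s^2\Phi(c_2s)+t^{-2}\lesssim s^2/t\qquad(s\ge s_*).
\end{equation}
Next,
\[
\Phi(s)=\ip{F_su,Lu}+\sum_j\ip{[X_j,E_s]u,X_ju}.
\]
We have $\|Lu\|_2\le1/t$, $\Psi'=2\|D_su\|_2^2$ and $\Phi'=2\sum_j\|D_sX_ju\|_2^2$. So Lemma \ref{crit}(i) yields
\begin{equation}\label{cacc}
\Phi\le t^{-1}\Psi^{1/2}+C(\Phi'\Psi')^{1/2}.
\end{equation}

For $0<\beta\le1/2$ consider the finite integrals
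\[
I_1=\int_{s_*}^\infty s^{-1-\beta}\Phi(s)\,ds,\qquad I_2=\int_{s_*}^\infty s^{-3-\beta}\Psi(s)\,ds .
\]
By \eqref{hardy}, $I_2\le C(I_1+t^{-2})$, with $C$ independent of $\beta$. Integration by parts gives
\[
\int_{s_*}^\infty s^{-\beta}\Phi'\,ds\le\beta I_1,\qquad\int_{s_*}^\infty s^{-2-\beta}\Psi'\,ds\le3I_2 .
\]
Multiply \eqref{cacc} by $s^{-1-\beta}$ and integrate. The Cauchy--Schwarz inequality gives
\[
I_1\le\frac Ct\int_0^\infty s^{-1-\beta}\min\Big\{\frac s{\sqrt t},1\Big\}ds+C(\beta I_1I_2)^{1/2}
\le C_\beta t^{-1-\beta/2}+C\sqrt\beta\,(I_1+t^{-2}).
\]
Fix $\beta$ so small that $C\sqrt\beta\le1/2$. Then $I_1\lesssim t^{-1-\beta/2}$. By monotonicity, $\Phi(s)\le\beta s^\beta I_1$ for $s\ge s_*$, which is the first estimate. The second follows from it and \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
We take $b=\beta/8$. Let $\|f\|_2=1$.

\medskip

\noindent\textbf{Step 1: vector fields in $\n$.} By (F1), $YP_1$ is bounded on $L^2$. Also $YP_1w=\int R_g\Ad(g^{-1})Yw\,d\mu_1(g)$, so $\|YP_1w\|_2\lesssim\|\nabla_Nw\|_2$. With $u=P_{t-1}f$ and $s=1+\log t$, Proposition \ref{decay} gives
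\[
\|YP_tf\|_2\lesssim\|F_su\|_2+\|\nabla_NE_su\|_2\lesssim(s/\sqrt t)^{1+\beta/2}+e^{-s}\lesssim t^{-1/2-b}.
\]

\medskip

\noindent\textbf{Step 2: the H\"older estimate.} The $X_j$ span $\g$ modulo $\n$. By Step 1 we may therefore assume that $X=X_j$. We may also assume that $\delta:=(1+d(h))/\sqrt t\le1$. Put
\[
u=P_tf,\qquad s=c_1d(h)+1+\log t .
\]
Since $\delta\ge t^{-1/2}$, we have $s/\sqrt t\lesssim\delta^{1/2}$. Split $u=u_0+u_1$, where
\[
u_0=\frac1s\int_s^{2s}F_\sigma u\,d\sigma,\qquad u_1=\frac1s\int_s^{2s}E_\sigma u\,d\sigma .
\]

The part $u_0$ near the boundary is small. Indeed, $\|u_0\|_2\le\|u\|_{(2s)}$. Moreover $\int_s^{2s}\|D_\sigma w\|_2^2\,d\sigma\le\|w\|_{(2s)}^2$, so Lemma \ref{crit}(i) gives
\[
\|\nabla u_0\|_2\lesssim\|\nabla u\|_{(2s)}+s^{-1}\|u\|_{(2s)} .
\]
By Proposition \ref{decay},
\begin{equation}\label{u0}
\|u_0\|_2\lesssim\delta^{1/2},\qquad\|\nabla u_0\|_2\lesssim t^{-1/2}\delta^{\beta/4}.
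\end{equation}

On the interior part $u_1$, derivatives almost commute with $R_h$. Indeed, $\|\nabla_Nu_1\|_2\le e^{-s}$, so by \eqref{Ad} the function $v=R_hu_1$ satisfies
\begin{equation}\label{u1}
\|X_jv-R_hX_ju_1\|_2\lesssim e^{c_1d(h)-s}\le t^{-1/2}\delta .
\end{equation}

From \eqref{u0} and \eqref{u1} we get $\|\nabla v\|_2\le\|\nabla u\|_2+Ct^{-1/2}\delta^{\beta/4}$. From \eqref{u0} and \eqref{path} we get $\|v-u\|_2\lesssim\delta^{1/2}$. Consequently
\[
\|\nabla(v-u)\|_2^2=\|\nabla v\|_2^2-\|\nabla u\|_2^2-2\ip{v-u,Lu}\lesssim t^{-1}\delta^{\beta/4}.
\]
Each of the three terms on the right of
\[
(R_h-1)X_ju=R_hX_ju_0+(R_hX_ju_1-X_jv)+X_j(v-u)
\]
therefore has norm $O(t^{-1/2}\delta^{\beta/8})$.
\end{proof}

\section{Maximal functions associated with the heat measures}

The aim of this section is Proposition \ref{key}. Choose ideals $\n=\g_1\supset\g_2\supset\dots\supset\g_{D+1}=0$ of $\g$ such that each $\g_i/\g_{i+1}$ is an irreducible $\g$-module. The nilpotent ideal $\n$ acts trivially on these modules, and $A$ is abelian. So for a suitable norm on $\g_i/\g_{i+1}$,
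\begin{equation}\label{weight}
|\Ad(g)v|=e^{\alpha_i(g)}|v|\qquad(v\in\g_i/\g_{i+1}),
\end{equation}
where $\alpha_i:G\to\R$ is a homomorphism which is trivial on $N$. By \eqref{H}, $\alpha_i\ne0$. Thus $\alpha_i(Z_k)$ is a nondegenerate centred Gaussian random walk. Let $\Pi_i$ be the law of $Z_k$ at the first time $k$ for which $\alpha_i(Z_k)>0$. It is a probability measure on $G$.

Put $G_0=G$, and $G_i=\exp\g_i$ for $i\ge1$. We call a signed measure \emph{balanced at level $i$} if its image in $G/G_i$ is zero. This property is preserved by convolution. At level $0$ it means that the total mass vanishes, and at level $D+1$ it means that the measure vanishes.

Let $\A$ be the class of probability measures of the two forms
\[
\sum_{k\ge0}w_k\mu_k\quad(w_0\ge w_1\ge\dots\ge0),\qquad\qquad
\frac1{nn'}\sum_{0\le a<n}\ \sum_{0\le a'<n'}\Pi_i^{*a}*\check\Pi_i^{*a'} ,
\]
where $\mu_0$ is the unit mass at the identity. For a fixed nonzero $H\in\ab$, let $\lambda_\ell$ be the uniform probability measure on $\{\exp sH:|s|\le\ell\}$.

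\begin{lem}\label{vv}
Let $1<p,u<\infty$. For every sequence $(\theta_k)$ in $\A\cup\{\lambda_\ell:\ell>0\}$,
\[
\Big\|\Big(\sum_k|R_{\theta_k}f_k|^u\Big)^{1/u}\Big\|_p\lesssim\Big\|\Big(\sum_k|f_k|^u\Big)^{1/u}\Big\|_p,
\]
with a constant independent of the sequence.
\end{lem}

\begin{proof}
For a probability measure $\Pi$ on $G$, the operator $R_\Pi$ is a positive contraction of $L^1$ and of $L^\infty$. By the Hopf--Dunford--Schwartz theorem \cite[Section VIII.6]{DS}, the maximal operator
\[
\mathcal M_\Pi f=\sup_{n\ge1}\frac1n\sum_{0\le a<n}R_\Pi^a|f|
\]
is bounded on $L^p$ for all $p>1$. For $\theta\in\A$,
\[
R_\theta|f|\le\mathcal M_{\mu_1}f+\sum_i\mathcal M_{\Pi_i}\mathcal M_{\check\Pi_i}f .
\]
The operators $R_{\lambda_\ell}$ are controlled by the Hardy--Littlewood maximal operator in the direction $H$. This proves the inequality with $u=\infty$. The family of measures is stable under $\theta\mapsto\check\theta$, so duality gives $u=1$. Interpolation gives the remaining $u$.
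\end{proof}

For $s\ge1$ put $\vartheta=s/(1+s)$ and
\begin{equation}\label{res}
\mu^{(s)}=(1-\vartheta)\sum_{k\ge0}\vartheta^k\mu_k\in\A,\qquad\text{so that}\qquad R_{\mu^{(s)}}=\big(1+s(1-P_1)\big)^{-1}.
\end{equation}
This is the law of $Z_\zeta$, where $\zeta$ is an independent geometric time with mean $s$. Distinguishing the cases $\zeta\le\Lambda s$ and $\zeta>\Lambda s$, we get from Lemma \ref{geom}(ii)
\begin{equation}\label{tail}
\mu^{(s)}\{d>\Lambda\sqrt s\}\lesssim e^{-c\sqrt\Lambda}\qquad(\Lambda\ge1).
\end{equation}

\begin{lem}\label{WH}
Let $1\le i\le D$, $s\ge1$ and $M\ge\Lambda\ge1$. There is a measure $\sigma$ with $0\le\sigma\le\mu^{(s)}$ and the following properties.
\begin{enumerate}[\rm (i)]
\item If $z\in G_i$ and $d(z)\le M$, then the image of $z\sigma-\sigma$ in $G/G_{i+1}$ has norm $O(e^{-M})$.
\item $\mu^{(s)}-\sigma\le CM\Lambda s^{-1/2}\theta+\varrho$, where $\theta\in\A$, $\varrho\ge0$ and $\|\varrho\|\lesssim e^{-\Lambda/2}$.
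\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{geom}(i), there is $c_3$ such that $|\log z|\le e^{c_3M}$ for $z$ as in (i). Put $S_k=\alpha_i(Z_k)$, and let $\tau$ be the first $k$ with $S_k\ge(c_3+1)M$. Define $\sigma=\Pb(Z_\zeta\in\cdot\,;\tau<\zeta)$.

(i) By the Markov property,
\[
\sigma=\Ex\big[\vartheta^{\tau+1}Z_\tau(\mu_1*\mu^{(s)})\big].
\]
Write $zZ_\tau=Z_\tau(Z_\tau^{-1}zZ_\tau)$. By \eqref{weight}, the element $Z_\tau^{-1}zZ_\tau$ is congruent modulo $G_{i+1}$ to some $\exp Y$ with $|Y|\lesssim e^{-M}$. By (F1), $\|(\exp Y)\mu_1-\mu_1\|\lesssim e^{-M}$, and (i) follows.

(ii) Let $0=T_0<T_1<\cdots$ be the ladder times, at which $S_k$ exceeds all its earlier values. Put $\Xi=\Ex[\vartheta^{T_1};Z_{T_1}\in\cdot\,]$, so that $\Xi\le\Pi_i$. By the Markov property,
\[
\Pb(Z_\zeta\in\cdot\,;T_a\le\zeta<T_{a+1})=(1-\vartheta)\,\Xi^{*a}*\sum_{k\ge0}\vartheta^k\,\Pb(Z_k\in\cdot\,;S_1,\dots,S_k\le0).
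\]
The reversed steps $\xi_k^{-1},\dots,\xi_1^{-1}$ are again independent with law $\mu_1$, and their product is $Z_k^{-1}$. Up to a null set, $S_1,\dots,S_k\le0$ holds exactly when $k$ is a ladder time of this reversed walk. Hence
\begin{equation}\label{fact}
\Pb(Z_\zeta\in\cdot\,;T_a\le\zeta<T_{a+1})=\frac1{1+s}\sum_{a'\ge0}\Xi^{*a}*\check\Xi^{*a'} .
\end{equation}
Summing over $a$ and comparing masses, we find $\|\Xi\|=1-(1+s)^{-1/2}$. So the terms with $a'\ge n':=\lceil\Lambda\sqrt s\rceil$, summed over all $a$, have mass $\|\Xi\|^{n'}\le e^{-\Lambda/2}$.

The increments of $S_{T_n}$ are independent, identically distributed and positive. Therefore
\[
\Pb(\tau>T_n)\le e^{(c_3+1)M}\big(\Ex\, e^{-S_{T_1}}\big)^n\le e^{-M}
\]
for $n=\lceil CM\rceil$ with $C$ large. Outside this event, $\zeta\le\tau$ implies $\zeta<T_{n+1}$. By \eqref{fact},
\[
\mu^{(s)}-\sigma\le\frac1{1+s}\sum_{a\le n}\sum_{a'<n'}\Pi_i^{*a}*\check\Pi_i^{*a'}+\varrho,\qquad\|\varrho\|\le e^{-M}+e^{-\Lambda/2}.
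\]
Since $(n+1)n'/(1+s)\lesssim M\Lambda s^{-1/2}$, this gives (ii).
\end{proof}

One convolution with $\mu^{(s)}$ raises the level of a measure, except for a small part.

\begin{lem}\label{step}
Let $0\le i\le D$, $s\ge1$ and $M\ge\Lambda\ge1$. Let $\nu$ be balanced at level $i$, and put $\varepsilon=|\nu|\{d>M\}+e^{-\Lambda/2}\|\nu\|$. Then $\nu*\mu^{(s)}=\nu'+\nu''$, where $\nu'$ is balanced at level $i+1$ and $\nu''$ is balanced at level $i$. Moreover,
\[
|\nu'|,|\nu''|\le2|\nu|*\mu^{(s)},\qquad|\nu''|\le CM\Lambda s^{-1/2}\,|\nu|*\theta+\varrho,
\]
with $\theta\in\A$, $\varrho\ge0$ and $\|\varrho\|\lesssim\varepsilon$.
\end{lem}

\begin{proof}
Let $\pi:G\to G/G_{i+1}$ be the projection, and denote images under $\pi$ by a bar. If $|\chi|\le\Theta$, we define the \emph{lift of $\bar\chi$ along $\Theta$} to be
\[
\tilde\chi=\Big(\frac{d\bar\chi}{d\bar\Theta}\circ\pi\Big)\Theta .
\]
Then $|\tilde\chi|\le\Theta$ and $\|\tilde\chi\|=\|\bar\chi\|$, and $\chi-\tilde\chi$ is balanced at level $i+1$. In both cases below $\nu'$ is balanced at level $i+1$. It follows that $\nu''=\nu*\mu^{(s)}-\nu'$ is balanced at level $i$.

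\medskip

\noindent\textbf{Case 1: $i=0$.} Here $G/G_1=A$. Let $\chi_k=\nu*\mu_k$, and let $\tilde\chi_k$ be the lift of $\bar\chi_k$ along $\Theta_k=|\nu|*\mu_k$. Define
\[
\nu''=(1-\vartheta)\sum_k\vartheta^k\tilde\chi_k,\qquad\nu'=\nu*\mu^{(s)}-\nu''.
\]
Suppose that $k\ge M^2\Lambda^2$. Since $\nu(G)=0$, the density of $\bar\chi_k$ at $x\in A$ is
\[
\int\big(\gamma_k(x-\pi y)-\gamma_k(x)\big)\,d\nu(y).
\]
If $d(y)\le M$ and $|x|\le\Lambda\sqrt k$, the integrand is at most $CM\Lambda k^{-1/2}\gamma_k(x-\pi y)$ in absolute value. The remaining pairs $(x,y)$ contribute a measure of norm $O(\varepsilon)$. For $k<M^2\Lambda^2$ we simply use $|\tilde\chi_k|\le\Theta_k$. Thus, for all $k\ge0$,
\[
|\tilde\chi_k|\le C\min\{1,M\Lambda k^{-1/2}\}\,\Theta_k+\varrho_k,\qquad\|\varrho_k\|\lesssim\varepsilon .
\]
The numbers $(1-\vartheta)\vartheta^k\min\{1,M\Lambda k^{-1/2}\}$ are nonincreasing in $k$, and their sum is $O(M\Lambda s^{-1/2})$. This gives the bound for $\nu''$.

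\medskip

\noindent\textbf{Case 2: $i\ge1$.} For $x=(\exp Y)a$ with $Y\in\n$, let $x^\flat=(\exp Y^\flat)a$, where $Y^\flat$ is the component of $Y$ orthogonal to $\g_i$. Then $x^\flat\in xG_i$, and $x^\flat$ depends only on the coset $xG_i$. By Lemma \ref{geom}(i), if $d(x)\le M$, then $x=x^\flat z$ with $z\in G_i$ and $d(z)\le CM$.

Take $\sigma$ from Lemma \ref{WH}, with $CM$ in place of $M$. Since $\nu$ is balanced at level $i$,
\[
\chi:=\nu*\sigma=\int(x\sigma-x^\flat\sigma)\,d\nu(x).
\]
Lemma \ref{WH}(i) now shows that $\|\bar\chi\|\lesssim\varepsilon$. Let $\tilde\chi$ be the lift of $\bar\chi$ along $|\nu|*\sigma$, and put
\[
\nu'=\chi-\tilde\chi,\qquad\nu''=\nu*(\mu^{(s)}-\sigma)+\tilde\chi .
\]
The bound for $\nu''$ follows from Lemma \ref{WH}(ii).
\end{proof}

We now iterate over many scales. At most $D$ scales are lost in raising the level, and each of the others gives a gain.

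\begin{prop}\label{key}
Let $\epsilon\in(0,1)$, and fix an integer $J\ge(D+2)/\epsilon$. For $m\ge1$ and $0<\delta<1$ put
\[
s_l=m^2\delta^{-2l/J},\qquad\omega=\mu^{(s_1)}*\dots*\mu^{(s_J)} .
\]
If $\nu(G)=0$ and $\int e^{d(x)/m}\,d|\nu|(x)\le1$, then
\begin{equation}\label{keyest}
|\nu*\omega|\le C\delta^{1-\epsilon}\,|\nu|*\omega'+\varrho .
\end{equation}
Here $\omega'$ is a sum of $2^J$ convolution products, each of $J$ elements of $\A$. The remainder satisfies $0\le\varrho\le|\nu|*\omega$, and $\|\varrho\|\le C_n\delta^n$ for every $n$. The constants do not depend on $m$, $\delta$ or $\nu$.
\end{prop}

\begin{proof}
Put $\Lambda=\delta^{-1/J^2}$, $s_0=m^2$ and $M_l=\Lambda\sqrt{s_{l-1}}$. Then $M_l\ge\Lambda$ and
\begin{equation}\label{gain}
M_l\Lambda s_l^{-1/2}=\delta^{1/J-2/J^2}\le1 .
\end{equation}
We call a quantity negligible if it is $O(\delta^n)$ for every $n$.

Assign level $0$ to $\nu$, and convolve with $\mu^{(s_1)},\dots,\mu^{(s_J)}$ in turn. At the $l$-th step, split each piece by Lemma \ref{step}, with $s=s_l$ and $M=M_l$. The part $\nu'$ is assigned the next level, and the part $\nu''$ keeps its level. Pieces of level $D+1$ are zero, and we discard them.

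Before the $l$-th step, the variation of each piece is at most
\[
2^{l-1}|\nu|*\mu^{(s_1)}*\dots*\mu^{(s_{l-1})}.
\]
By \eqref{tail} and the hypothesis on $\nu$, this measure has negligible mass on $\{d>M_l\}$. So every remainder produced by Lemma \ref{step} has negligible mass. By \eqref{gain}, it stays negligible under the later convolutions.

A piece which survives all $J$ steps was of type $\nu'$ at most $D$ times, and so of type $\nu''$ at least $J-D$ times. Up to a measure of negligible mass, its variation is therefore at most
\[
C\delta^{(1/J-2/J^2)(J-D)}\,|\nu|*\theta_1*\dots*\theta_J,\qquad\theta_l\in\A .
\]
The exponent of $\delta$ is $(1-2/J)(1-D/J)\ge1-\epsilon$. Summing over the pieces gives \eqref{keyest} with a remainder of negligible mass. Finally, replace $\varrho$ by the positive part of $|\nu*\omega|-C\delta^{1-\epsilon}|\nu|*\omega'$. This measure is bounded both by the old $\varrho$ and by $|\nu|*\omega$.
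\end{proof}

\section{Boundedness of the Riesz transforms}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $p\ne2$, and choose $q\in(1,\infty)$ so that $p$ lies strictly between $2$ and $q$. For $X\in\g$ put
\[
K_t^X=t^{3/2}XLP_t=\big(\sqrt t\,XP_{t/2}\big)\big(tLP_{t/2}\big).
\]
By the spectral theorem,
\[
\Gamma(3/2)\,X_jL^{-1/2}=\lim_{T\to\infty}\int_0^TK_t^{X_j}\,\frac{dt}t
\]
strongly on $L^2$. The function $(c_0+\lambda)^{1/2}\int_0^4t^{1/2}\lambda e^{-t\lambda}\,dt$ is bounded on every sector of half-angle less than $\pi/2$. By (F2) and (F3), the integral over $(0,4)$ is bounded on $L^p$. It therefore suffices to prove
\begin{equation}\label{goal}
\sup_{T>4}\Big\|\int_4^TK_t^X\,\frac{dt}t\Big\|_{p\to p}<\infty
\end{equation}
for $X\in\n$ and for $X\in\ab$.

We shall use the following remark twice. Let $\omega$ be as in Proposition \ref{key}, with $s_J=t$. By \eqref{res},
\begin{equation}\label{psi}
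tLP_t=R_\omega\,\psi_t(L),\qquad\psi_t(\lambda)=t\lambda e^{-t\lambda}\prod_{l=1}^J\big(1+s_l(1-e^{-\lambda})\big).
\end{equation}
For $\operatorname{Re}\lambda>0$ we have $|\psi_t(\lambda)|\le t|\lambda|(1+t|\lambda|)^Je^{-t\operatorname{Re}\lambda}$.

\medskip

\noindent\textbf{Step 1: a bound with a small loss.} We claim that, for every $\epsilon\in(0,1)$,
\begin{equation}\label{loss}
\|K_t^X\|_{q\to q}\lesssim t^{\epsilon/2}\qquad(t\ge4).
\end{equation}
Apply Proposition \ref{key} to a multiple of $\nu_X$, with $m=1$ and $\delta=t^{-1/2}$. It gives $\|\nu_X*\omega\|\lesssim t^{-(1-\epsilon)/2}$. By \eqref{psi},
\[
K_t^X=\sqrt t\,R_{\nu_X*\omega}\,\tilde\psi_t(L),\qquad\tilde\psi_t(\lambda)=e^\lambda\psi_t(\lambda).
\]
By (F2), the operators $\tilde\psi_t(L)$, $t\ge4$, are uniformly bounded on $L^q$. This proves \eqref{loss}.

\medskip

\noindent\textbf{Step 2: the case $X\in\n$.} By Theorem \ref{holder}, $\|K_t^X\|_{2\to2}\lesssim t^{-b}$. Interpolating with \eqref{loss} for small $\epsilon$ gives $\|K_t^X\|_{p\to p}\lesssim t^{-c}$. So the integral in \eqref{goal} converges absolutely.

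\medskip

\noindent\textbf{Step 3: the case $X=H\in\ab\setminus\{0\}$, small scales.} Write $K_t=K_t^H$. In the coordinates $na$, the operators $R_{\exp sH}$ are Euclidean translations in $a$. Fix a real odd $\phi\in C_c^\infty(-1,1)$ with $\int_0^\infty|\hat\phi(\ell)|^2\,d\ell/\ell=1$, and put
\[
Q_\ell=\int\phi(s)R_{\exp\ell sH}\,ds,\qquad S=\int_1^\infty Q_\ell^*Q_\ell\,\frac{d\ell}\ell .
\]
Then $S=\int\chi(s)R_{\exp sH}\,ds$ for a Schwartz function $\chi$ with integral $1$. Theorem \ref{holder} gives $\|(1-S)K_t\|_{2\to2}\lesssim t^{-b/2}$. As in Step 2, $\int_4^\infty\|(1-S)K_t\|_{p\to p}\,dt/t<\infty$. It remains to prove \eqref{goal} with $SK_t$ in place of $K_t^X$.

\medskip

\noindent\textbf{Step 4: the case $X=H$, large scales.} For $\delta>0$ and $\tau\in[1,4)$ let
\[
\mathcal T=\{t=\tau4^k:\ k\ge1,\ \delta\sqrt t\ge1\},\qquad
\mathcal G_{\delta,\tau}f=\Big(\sum_{t\in\mathcal T}|Q_{\delta\sqrt t}K_tf|^2\Big)^{1/2}.
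\]
Substitute $\ell=\delta\sqrt t$ in
\[
\int_4^T\ip{SK_tf,g}\,\frac{dt}t=\int_4^T\!\!\int_1^\infty\ip{Q_\ell K_tf,Q_\ell g}\,\frac{d\ell}\ell\frac{dt}t .
\]
The one-dimensional Littlewood--Paley inequality gives $\|(\sum_{t\in\mathcal T}|Q_{\delta\sqrt t}\,g|^2)^{1/2}\|_{p'}\lesssim\|g\|_{p'}$, uniformly in $\delta$ and $\tau$. Hence, for $f\in L^2\cap L^p$ and $g\in L^2\cap L^{p'}$,
\begin{equation}\label{pair}
\Big|\int_4^T\ip{SK_tf,g}\,\frac{dt}t\Big|\lesssim\|g\|_{p'}\int_0^\infty\sup_\tau\|\mathcal G_{\delta,\tau}f\|_p\,\frac{d\delta}\delta .
\end{equation}

Integration by parts shows that $Q_\ell H=\ell^{-1}R_{\nu_\ell}$, where $\nu_\ell$ is the image of $-\phi'(s)\,ds$ under $s\mapsto\exp\ell sH$. We have $\nu_\ell(G)=0$ and $|\nu_\ell|\le C\lambda_\ell$. For $\ell\ge1$, $\nu_\ell$ is supported in $\{d\le C\ell\}$. Thus
\begin{equation}\label{QK}
Q_\ell K_t=\delta^{-1}R_{\nu_\ell}\,tLP_t\qquad(\ell=\delta\sqrt t).
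\end{equation}

For $\delta\ge1$, \eqref{QK}, Lemma \ref{vv} and (F2) give $\|\mathcal G_{\delta,\tau}f\|_p\lesssim\delta^{-1}\|f\|_p$.

Now let $\delta<1$. Since $\int\phi=0$, Theorem \ref{holder} gives $\|Q_{\delta\sqrt t}\sqrt t\,HP_{t/2}\|_{2\to2}\lesssim\delta^b$ for $t\in\mathcal T$. By the spectral theorem, $\sum_{t\in\mathcal T}\|tLP_{t/2}f\|_2^2\lesssim\|f\|_2^2$. Therefore
\begin{equation}\label{G2}
\|\mathcal G_{\delta,\tau}f\|_2\lesssim\delta^b\|f\|_2 .
\end{equation}

For the estimate on $L^q$, let $t\in\mathcal T$ and $\ell=\delta\sqrt t$. Apply Proposition \ref{key} to a fixed multiple of $\nu_\ell$, with $m=\ell$, so that $s_J=t$. Call the resulting measures $\omega_t$, $\omega_t'$, $\varrho_t$, and put $f_t=\psi_t(L)f$. Fix $1<u<\min\{2,q\}$. By H\"older's inequality,
\[
R_{\varrho_t}|f_t|\le\|\varrho_t\|^{1-1/u}\big(R_{\varrho_t}|f_t|^u\big)^{1/u}\lesssim\delta\,\big(R_{\lambda_\ell*\omega_t}|f_t|^u\big)^{1/u}.
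\]
Combining this with \eqref{keyest}, \eqref{psi} and \eqref{QK}, we obtain the pointwise bound
\[
|Q_\ell K_tf|\lesssim\delta^{-\epsilon}R_{\lambda_\ell*\omega_t'}|f_t|+\big(R_{\lambda_\ell*\omega_t}|f_t|^u\big)^{1/u}.
\]
Apply Lemma \ref{vv} $J+1$ times, in $L^q(\ell^2)$ for the first term and in $L^{q/u}(\ell^{2/u})$ for the second. The sum $\sum_{t\in\mathcal T}|\psi_t(\lambda)|$ is uniformly bounded on the sector in (F2). So
\begin{equation}\label{Gq}
\|\mathcal G_{\delta,\tau}f\|_q\lesssim\delta^{-\epsilon}\Big\|\Big(\sum_{t\in\mathcal T}|f_t|^2\Big)^{1/2}\Big\|_q\lesssim\delta^{-\epsilon}\|f\|_q .
\end{equation}

Interpolate \eqref{G2} and \eqref{Gq}, with $\epsilon$ small. We get $\|\mathcal G_{\delta,\tau}f\|_p\lesssim\delta^c\|f\|_p$ for $\delta<1$, uniformly in $\tau$. The right side of \eqref{pair} is therefore $O(\|f\|_p\|g\|_{p'})$. This proves \eqref{goal}, and the theorem follows.
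\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\mathcal R_j=X_jL^{-1/2}$. By Theorem \ref{main} and duality, both $\mathcal R_j$ and $\mathcal R_j^*$ are bounded on $L^p(G)$. Since $\sum_j\mathcal R_j^*\mathcal R_j=1$ on $L^2(G)$, we have
\[
X_jf=\mathcal R_jL^{1/2}f,\qquad L^{1/2}f=\sum_j\mathcal R_j^*X_jf,\qquad X_iL^{-1}X_j=-\mathcal R_i\mathcal R_j^* .
\]
Both assertions follow.
\end{proof}

\end{document}
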